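\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A short proof of the Buffon needle power law\\
for rational product Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A,B\subset\Q$ be finite sets with at least two elements each, let
$L=|A||B|$, and let $S_N$ be the $L^{-N}$-neighbourhood of the self-similar
set generated by the maps $z\mapsto z/L+a+ib$, $a\in A$, $b\in B$.
Bond, {\L}aba and Volberg showed that the Favard length of $S_N$ is at most
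$CN^{-p/\log\log N}$ when $|A|,|B|\leq 6$. We give a short, self-contained
proof of the stronger bound $CN^{-p}$, valid for all $A$ and $B$. A greedy
colouring of a finite graph replaces both Baker's theorem and the theory of
vanishing sums of roots of unity.
\end{abstract}

\section{Introduction}

Write $\proj_\theta(z)=\mathrm{Re}(e^{-i\theta}z)$. The chance that a long
needle, dropped at random near a bounded Borel set $S\subset\C$, will hit
that set is proportional to its \textbf{Favard length}
\[
\Fav(S)=\frac1\pi\int_0^\pi|\proj_\theta(S)|\,d\theta .
\]
Here $|\cdot|$ is Lebesgue measure; for finite sets it will mean cardinality.

Fix finite sets $A,B\subset\Q$ with $|A|,|B|\geq2$, and put $L=|A||B|$. The
associated \textbf{rational product Cantor set} $S_\infty$ is the attractor of
the $L$ maps $z\mapsto z/L+a+ib$, $(a,b)\in A\times B$. We denote its
$L^{-N}$-neighbourhood by $S_N$. Besicovitch's projection theorem gives
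$\Fav(S_N)\to0$, but it provides no rate.

Peres and Solomyak \cite{PS} found the first explicit rate for sets of this
kind. Nazarov, Peres and Volberg \cite{NPV} obtained a power law
$\Fav(S_N)\lesssim N^{-p}$ for the four-corner set, and {\L}aba and Zhai
\cite{LZ} extended it to product sets with a projection of positive length.
Without any product structure, Bond and Volberg \cite{BV} proved the bound
$e^{-c\sqrt{\log N}}$. For sets of positive length the decay cannot be faster
than $N^{-1}$, by a theorem of Mattila \cite{Mattila}. Marshall and
Uriarte-Tuero \cite{MU} have recently reached that rate, up to logarithms, for
the four-corner set.

The main theorem of Bond, {\L}aba and Volberg \cite[Theorem 1.2]{BLV} states
that
\begin{equation}\label{blv}
\Fav(S_N)\lesssim N^{-p/\log\log N}\qquad\text{if }|A|,|B|\leq6 .
\end{equation}
{\L}aba and Marshall \cite{LM} raised $6$ to $10$. Marshall \cite{Marshall}
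sharpened the combinatorial part of the proof, and treated further classes of
digit sets as well as higher dimensions. All three papers need arithmetic
information about $A$ and $B$. Our purpose is to give a much shorter argument
which needs none, and which also removes the factor $\log\log N$.

\begin{theorem}\label{main}
For all finite $A,B\subset\Q$ with $|A|,|B|\geq2$, there are $C,p>0$ such that
$\Fav(S_N)\leq CN^{-p}$ for every $N\geq1$.
\end{theorem}

This contains \eqref{blv} and its variants \cite[Theorems 1.6 and 1.7]{BLV}.
We do not address the separate result of \cite{BLV} on non-product sets with
$L=4$, and we do not optimize $p$.

The central object is the product
\[
P_{A,m}(\xi)=\prod_{k=0}^{m-1}\phi_A(L^k\xi),\qquad\text{where }\
\phi_A(\xi)=\frac1{|A|}\sum_{a\in A}e^{2\pi ia\xi}.
\]
As in \cite{BLV}, we look for a large set $\Gamma$ such that $|P_{A,m}|$ can be
bounded from below on the \textbf{difference set} $\Gamma-\Gamma$. The
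construction in \cite{BLV} imposes one condition on $\Gamma$ for each of the
$m$ factors. Each condition costs a fixed proportion of the measure, and
deciding whether that cost is affordable leads to vanishing sums of roots of
unity. This is the origin of the restriction on $|A|$ and $|B|$. The irrational
zeroes of $\phi_A$ are treated there by Baker's theorem, which is the origin of
the $\log\log N$.

The new idea is to impose just one condition for each \textbf{block} of $q$
consecutive factors, where $q$ is a large constant. If $P_{A,q}(\xi)=0$, then
$L^q\xi$ is one of only $O(q)$ points modulo $1$. By a greedy colouring,
differences can be kept away from all the non-zero points on this list at the
cost of a factor $O(q)$ in measure, whereas we can afford a cost exponential in
$q$. The point $0$ cannot be avoided, but its contribution telescopes from one
block to the next. The arithmetic nature of the zeroes never enters.

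The surrounding scheme is that of \cite{NPV}: propagation of stacks by
self-similarity, pigeonholing in frequency, Salem's positivity argument, and an
average over directions which exploits the product structure (see also
\cite{LZ}). From \cite{BLV} we take the use of Salem's argument on a difference
set and the selection of $\Gamma$ by pigeonholing. Telescoping products are used
for special zeroes in both papers. Colour classes are a standard source of sets
with forbidden differences; see for instance \cite{PSch}. We shorten the scheme
by discarding the tall stacks at the outset, so that neither the $L^2$ estimate
for the counting function from \cite{NPV} nor the Poisson localization lemma
from \cite{BV} is needed. A related truncation, by a stopping time, appears in
\cite{MU}. No result from these papers is assumed below, and the most advanced
tool we use is Plancherel's theorem.

Throughout, $\|x\|$ is the distance from $x$ to $\Z$, and
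$\widehat\tau(\xi)=\int e^{2\pi ix\xi}\,d\tau(x)$. Implicit constants depend
only on $A$ and $B$.

\section{Preliminary reductions}

Translating $S_\infty$, or dilating it by a fixed factor, affects only the
constant in Theorem \ref{main}. We may therefore assume that $A,B$ consist of
non-negative integers and that
\[
S_\infty=\Big\{\sum_{k\geq1}L^{-k}(a_k+ib_k):\ a_k\in A,\ b_k\in B\Big\}.
\]
Let $|t|\leq1$, $D=\max A+\max B+2$ and $J=[-D,D]$. For a word
$w=((a_k,b_k))_{k=1}^n$ in $W_n=(A\times B)^n$, put
$x_w=\sum_{k=1}^nL^{-k}(a_k+tb_k)$, and define
\[
E_n=E_n(t)=\bigcup_{w\in W_n}(x_w+L^{-n}J).
\]
Then $J=E_0\supset E_1\supset\cdots$, and
\begin{equation}\label{selfsim}
E_{n+j}=\bigcup_{w\in W_n}(x_w+L^{-n}E_j).
\end{equation}
The map $x+iy\mapsto x+ty$ sends $S_N$ into $E_N(t)$, so
$|\proj_\theta(S_N)|\leq|E_N(\tan\theta)|$ when $|\tan\theta|\leq1$. The
remaining directions are covered by exchanging $A$ and $B$. It is thus enough
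to prove that
\begin{equation}\label{goal}
\int_{-1}^1|E_N(t)|\,dt\lesssim N^{-p}.
\end{equation}

\subsection{Discarding the stacks}

For the rest of this section, $T$ is a sufficiently large integer, $N=T^3$, and
$t$ is a direction for which
\begin{equation}\label{long}
\lambda:=|E_N(t)|\geq 1/T.\qquad\text{We put}\quad K:=2(|J|+1)/\lambda .
\end{equation}
Divide $\R$ into cells $[jL^{-n},(j+1)L^{-n})$. Call $w\in W_n$
\textbf{stacked} if the cell of $x_w$ contains $x_v$ for more than $K$ words
$v\in W_n$.

\begin{lemma}\label{stack}
For $1\leq n\leq T$, the proportion $\varepsilon$ of stacked words in $W_n$ is
at most $1/T$.
\end{lemma}

\begin{proof}
The stacked words occupy at most $\varepsilon L^n/K$ cells. Since
$E_j\subset J$, their contribution to \eqref{selfsim} has measure at most
$\varepsilon(|J|+1)/K=\varepsilon\lambda/2$. The other words contribute at most
$(1-\varepsilon)|E_j|$. Hence
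\[
|E_{n+j}|-\lambda/2\leq(1-\varepsilon)\big(|E_j|-\lambda/2\big).
\]
Applying this $T^2$ times, starting from $j=N-nT^2\geq0$, we get
$\lambda/2\leq(1-\varepsilon)^{T^2}|J|$. If $\varepsilon>1/T$, then
$1/(2T)\leq e^{-T}|J|$, which is false for large $T$.
\end{proof}

Let $\mu$ be the distribution of $\sum_{k\geq1}L^{-k}(a_k+tb_k)$ when the
digits are independent and uniformly distributed, and let $\mu^{(n)}$ be its
image under $x\mapsto L^{-n}x$. Thus
$\mu=(L^{-n}\sum_{w\in W_n}\delta_{x_w})*\mu^{(n)}$. Removing the stacked words
leaves
\[
\nu_n=L^{-n}\sum_{w\in W_n\text{ not stacked}}\delta_{x_w},
\qquad \mu_n=\nu_n*\mu^{(n)}.
\]
By Lemma \ref{stack}, $\mu-\mu_n$ is a non-negative measure of mass at most
$1/T$ for $1\leq n\leq T$. Each cell has $\nu_n$-measure at most $KL^{-n}$, and
$\mu_n$ is an average of translates of $\nu_n$. Therefore
\begin{equation}\label{density}
\nu_n(I),\ \mu_n(I)\leq3K|I|\qquad\text{for all intervals $I$ with }
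|I|\geq L^{-n}.
\end{equation}

\subsection{Passing to trigonometric polynomials}

We convert \eqref{density} into a Fourier estimate with a form of Gallagher's
lemma \cite{Gal}.

\begin{lemma}\label{gal}
Let $\tau$ be a finite complex measure on $\R$ with $|\tau|(I)\leq\kappa|I|$
for all intervals $I$ of length $1/R$. Then the integral of $|\widehat\tau|^2$
over any interval of length $R$ is at most $3\kappa\,|\tau|(\R)$.
\end{lemma}

\begin{proof}
After multiplying $\tau$ by a character, we may take the interval to be
$[-R/2,R/2]$. The function $f=\tau*R\mathbf 1_{[0,1/R]}$ satisfies
$|\widehat f|\geq\frac2\pi|\widehat\tau|$ there, and
$\int|\widehat f|^2=\int|f|^2\leq\sup|f|\int|f|\leq\kappa\,|\tau|(\R)$.
\end{proof}

Put $\rho=1/(6D)$. As $\mu$ is supported in $J$, we have
$\mathrm{Re}\,\widehat\mu\geq1/2$ on $[-\rho,\rho]$. Hence, for $s\geq1$ and
$|\xi|\leq\rho$,
\begin{equation}\label{muhat}
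|\widehat\mu(L^s\xi)|=|P_{A,s}(\xi)P_{B,s}(t\xi)\widehat\mu(\xi)|
\geq\tfrac12|P_{A,s}(\xi)P_{B,s}(t\xi)|.
\end{equation}
In what follows, trigonometric polynomials may have arbitrary real frequencies.

\begin{proposition}\label{weight}
Assume \eqref{long}, and let $1\leq s\leq T/2$ be an integer. There is a
trigonometric polynomial $G\geq0$, with non-negative coefficients and constant
term at least $L^s/2$, such that
\begin{gather}
\int_IG\lesssim K\quad\text{for every interval $I$ of length $L^{-s}$},
\label{local}\\
\int_{L^{-s}\leq|\xi|\leq\rho}|P_{A,s}(\xi)P_{B,s}(t\xi)|^2\,G(\xi)\,d\xi
\lesssim\frac{KL^s}{T}.\label{quiet}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{density} and Lemma \ref{gal},
$\int_{|\xi|\leq L^T}|\widehat{\mu_T}|^2\lesssim K$. No point belongs to more
than $s$ of the sets $\Omega_n=\{L^n\leq|\xi|<L^{n+s}\}$, $1\leq n\leq T-s$.
We can therefore fix such an $n$ with
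$\int_{\Omega_n}|\widehat{\mu_T}|^2\lesssim Ks/T$.

The measure $\tau=\mu_n-\mu_T$ has total variation at most $2/T$, and
$|\tau|(I)\leq6K|I|$ for $|I|=L^{-n}$ by \eqref{density}. Covering $\Omega_n$
by $2L^s$ intervals of length $L^n$ and using Lemma \ref{gal}, we obtain
$\int_{\Omega_n}|\widehat\tau|^2\lesssim KL^s/T$. Consequently
\begin{equation}\label{window}
\int_{\Omega_n}|\widehat{\mu_n}|^2\lesssim KL^s/T.
\end{equation}

Now take $G(\xi)=L^{n+s}|\widehat{\nu_n}(L^{n+s}\xi)|^2$. Its coefficients are
non-negative. At least $L^n/2$ words are not stacked, so the diagonal terms
contribute at least $L^s/2$ to its constant term. Lemma \ref{gal}, applied to
$\nu_n$ with $R=L^n$, gives \eqref{local}. Finally,
\[
|\widehat\mu(L^s\xi)|^2G(\xi)=L^{n+s}|\widehat{\mu_n}(L^{n+s}\xi)|^2,
\]
so \eqref{quiet} follows from \eqref{muhat} and \eqref{window}.
\end{proof}

\section{The main argument}

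Everything we need to know about the zeroes of $\phi_A$ is contained in the
next statement, which is proved in Section \ref{sec-gamma}.

\begin{proposition}\label{gamma}
There are integers $q,d\geq1$ and a constant $c\in(0,1)$, depending only on $A$
and $L$, with the following property. For every positive multiple $m$ of $q$
there is a finite union of intervals $\Gamma\subset[0,\rho]$ such that
$|\Gamma|\geq\rho\,2^{-m/2}$ and
\[
|P_{A,m}(\xi)|\geq c^m\|L^m\xi\|^d\qquad\text{for all }\xi\in\Gamma-\Gamma.
\]
\end{proposition}

Fix an integer $h$ with $L^h>\max B$. Let $m$ be a large multiple of $q$, and
set
\[
r=hLm,\qquad s=m+2r,\qquad T=C_1^m,\qquad N=T^3 .
\]
Since $r$ and $s$ are fixed multiples of $m$, we can choose the integer
$C_1\geq2$, independently of $m$, so that
\begin{equation}\label{Tchoice}
T\geq c^{-2m}L^{4rd+s}.
\end{equation}
In particular $s\leq T/2$. We will prove the pointwise bound
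\begin{equation}\label{pointwise}
|E_N(t)|\lesssim2^{-m/2}\,V(t),\qquad\text{where }\
V(t)=\sum_{|j|\leq L^m}|P_{B,r}(jt)|^2 .
\end{equation}
The term $j=0$ shows that $V\geq1$, so \eqref{pointwise} is trivial if
$|E_N(t)|<1/T$. We may thus assume \eqref{long} and take $G$ from Proposition
\ref{weight}. Split the product in \eqref{quiet} as
\[
P_{A,s}(\xi)P_{B,s}(t\xi)=P_{A,m}(\xi)\,Q(\xi),\qquad
Q(\xi)=P_{A,2r}(L^m\xi)\,P_{B,s}(t\xi).
\]
We will estimate $\int_{\Gamma-\Gamma}|Q|^2G$ from above and from below.

\subsection{The upper estimate}

\begin{lemma}\label{upper}
We have $\displaystyle\int_{\Gamma-\Gamma}|Q|^2G\lesssim K\,V(t)$.
\end{lemma}

\begin{proof}
Let $U$ be the union of the intervals $I_j=\{\xi:|L^m\xi-j|\leq L^{-2r}\}$ over
the integers $|j|\leq L^m$. Each of them has length $2L^{-s}$.

If $\xi\in(\Gamma-\Gamma)\setminus U$, then $L^{-s}\leq|\xi|\leq\rho$, and
$|P_{A,m}(\xi)|\geq c^mL^{-2rd}$ by Proposition \ref{gamma}. Using
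\eqref{quiet} and \eqref{Tchoice}, we get
\[
\int_{(\Gamma-\Gamma)\setminus U}|Q|^2G
\lesssim c^{-2m}L^{4rd}\,\frac{KL^s}{T}\leq K.
\]

On $U$ we keep only $r$ of the factors of $Q$, bounding the others by $1$.
Since $|P_{B,r}'|\lesssim L^r$, for $\xi\in I_j$ we have
\[
|Q(\xi)|\leq|P_{B,r}(tL^m\xi)|\leq|P_{B,r}(jt)|+O(L^{-r}).
\]
By \eqref{local}, $\int_U|Q|^2G\lesssim K\,(V(t)+L^{m-2r})$. As $m\leq2r$ and
$V\geq1$, the lemma follows.
\end{proof}

\subsection{Salem's argument}

\begin{lemma}\label{lower}
We have $\displaystyle\int_{\Gamma-\Gamma}|Q|^2G\gtrsim2^{m/2}$.
\end{lemma}

\begin{proof}
The function $Q$ is an average of $|A|^{2r}|B|^s=|A|^{-m}L^s$ exponentials, so
$|Q|^2$ has non-negative coefficients and constant term at least $|A|^mL^{-s}$.
Hence $\Psi=|Q|^2G$ has the form $\sum_\alpha\gamma_\alpha e^{2\pi i\alpha\xi}$
with all $\gamma_\alpha\geq0$ and $\gamma_0\geq|A|^m/2\geq2^{m-1}$. Since
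$\Psi\geq0$,
\[
|\Gamma|\int_{\Gamma-\Gamma}\Psi
\geq\int_\Gamma\int_\Gamma\Psi(y-y')\,dy\,dy'
=\sum_\alpha\gamma_\alpha\big|\widehat{\mathbf 1_\Gamma}(\alpha)\big|^2
\geq2^{m-1}|\Gamma|^2 .
\]
It remains to recall that $|\Gamma|\geq\rho\,2^{-m/2}$.
\end{proof}

\subsection{Averaging over the directions}

Lemmas \ref{upper} and \ref{lower} give $2^{m/2}\lesssim KV(t)$. By the
definition of $K$, this is \eqref{pointwise}.

To integrate it, note that
$|P_{B,r}(u)|\leq\big|\prod_{k=0}^{Lm-1}\phi_B(L^{hk}u)\big|$. The last product
is an average of $|B|^{Lm}$ exponentials whose frequencies are distinct
integers, by uniqueness of expansions in base $L^h$. For every integer
$j\neq0$, orthogonality then yields
\[
\int_{-1}^1|P_{B,r}(jt)|^2\,dt\leq2|B|^{-Lm}\leq2L^{-m}.
\]
Thus $\int_{-1}^1V\leq6$, and
\[
\int_{-1}^1|E_N(t)|\,dt\lesssim2^{-m/2}=N^{-p},\qquad
p=\frac{\log2}{6\log C_1}.
\]
This is \eqref{goal} for all large $N$ in the geometric progression
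$\{C_1^{3m}:m=q,2q,\dots\}$. Because $|E_N|$ is non-increasing in $N$,
\eqref{goal} holds for all $N$. Theorem \ref{main} is therefore proved once we
have Proposition \ref{gamma}.

\section{The construction of $\Gamma$}\label{sec-gamma}

We work on the circle $\T=\R/\Z$, with the convention
$\dist(y,\emptyset)=\infty$.

\subsection{A colouring of the circle}

\begin{lemma}\label{colour}
Let $F\subset\T\setminus\{0\}$ be finite, with $F=-F$. There are
$\eta\in(0,1)$ and a colouring of $\T$ with at most $4|F|+1$ colours, each
colour class being a finite union of arcs, such that $\dist(y-y',F)\geq\eta$
whenever $y$ and $y'$ have the same colour.
\end{lemma}

\begin{proof}
Cut $\T$ into half-open arcs of equal length $\eta\leq1/4$, where
$2\eta\leq\dist(0,F)$. Join two arcs $I,I'$ by an edge if $\dist(y-y',F)<\eta$
for some $y\in I$ and $y'\in I'$. This relation is symmetric because $F=-F$,
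and no arc is joined to itself, by the choice of $\eta$. Every neighbour of $I$
meets one of the sets $I-f+(-\eta,\eta)$, $f\in F$, and each of these sets
meets at most four arcs. All degrees are thus at most $4|F|$. Colour the arcs
one at a time, always choosing a colour not yet given to a neighbour.
\end{proof}

The number $\eta$ may be very small, but it will only affect the constant $c$.
The measure of $\Gamma$ is governed by the number of colours.

\subsection{Proof of Proposition \ref{gamma}}

Let $Z\subset\T$ be the zero set of $\phi_A$. It is finite, since $A\subset\Z$,
and $Z=-Z$. Fix $q$ so large that $4q|Z|+1\leq2^{q/2}$, and put
\[
M=L^q,\qquad F=\{L^k\zeta:\ \zeta\in Z,\ 1\leq k\leq q\}\setminus\{0\}\subset\T.
\]
Lemma \ref{colour} provides a number $\eta$ and a colouring of $\T$ with at
most $2^{q/2}$ colours.

We first estimate a single block. Let $d\geq1$ be an upper bound for the orders
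of the zeroes of $P_{A,q}$, and let $Y\subset\T$ consist of these zeroes
together with $0$. If $P_{A,q}(y)=0$, then $L^ky\in Z$ for some $0\leq k<q$;
hence $MY\subset F\cup\{0\}$. Since $P_{A,q}(0)=1$, the function
$|P_{A,q}(y)|\,\|y\|^d$ vanishes to order at most $d$ at each point of the
finite set $Y$, and it vanishes nowhere else. By compactness,
\[
|P_{A,q}(y)|\,\|y\|^d\gtrsim\dist(y,Y)^d\geq M^{-d}\dist(My,F\cup\{0\})^d .
\]
When $\dist(My,F)\geq\eta$, the last distance is at least
$\min(\eta,\|My\|)\geq\eta\|My\|$. So there is a $c\in(0,1)$, depending only on
$A$ and $L$, such that
\begin{equation}\label{block}
|P_{A,q}(y)|\,\|y\|^d\geq c\,\|My\|^d\qquad\text{whenever }\dist(My,F)\geq\eta.
\end{equation}

Now let $m=q\ell$. Sort the points $y\in[0,\rho]$ into classes according to the
colours of $My,M^2y,\dots,M^\ell y$ modulo $1$. There are at most $2^{m/2}$
classes, each a finite union of intervals. Let $\Gamma$ be one of largest
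measure, so that $|\Gamma|\geq\rho\,2^{-m/2}$.

If $\xi\in\Gamma-\Gamma$, then $\dist(M^j\xi,F)\geq\eta$ for $1\leq j\leq\ell$.
We may therefore apply \eqref{block} to $y=\xi,M\xi,\dots,M^{\ell-1}\xi$ in
turn:
\begin{align*}
|P_{A,m}(\xi)|&\geq\|\xi\|^d\prod_{j=0}^{\ell-1}|P_{A,q}(M^j\xi)|\\
&\geq c\,\|M\xi\|^d\prod_{j=1}^{\ell-1}|P_{A,q}(M^j\xi)|
\geq\dots\geq c^\ell\|M^\ell\xi\|^d\geq c^m\|L^m\xi\|^d .
\end{align*}
This proves Proposition \ref{gamma}, and with it Theorem \ref{main}.
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{BLV} M. Bond, I. {\L}aba, A. Volberg, \emph{Buffon's needle estimates
for rational product Cantor sets}, Amer. J. Math. 136 (2014), 357--391;
arXiv:1109.1031.

\bibitem{BV} M. Bond, A. Volberg, \emph{Buffon's needle landing near
Besicovitch irregular self-similar sets}, Indiana Univ. Math. J. 61 (2012),
2085--2109; arXiv:0912.5111.

\bibitem{Gal} P. X. Gallagher, \emph{A large sieve density estimate near
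$\sigma=1$}, Invent. Math. 11 (1970), 329--339.

\bibitem{LM} I. {\L}aba, C. Marshall, \emph{Vanishing sums of roots of unity
and the Favard length of self-similar product sets}, Discrete Analysis 2022:19,
31 pp.

\bibitem{LZ} I. {\L}aba, K. Zhai, \emph{The Favard length of product Cantor
sets}, Bull. London Math. Soc. 42 (2010), 997--1009; arXiv:0902.0964.

\bibitem{Marshall} C. Marshall, \emph{Improved power laws for the Favard length
problem in all dimensions}, arXiv:2509.02882.

\bibitem{MU} C. Marshall, I. Uriarte-Tuero, \emph{The Favard length of the
four-corner Cantor set}, arXiv:2612.32861.

\bibitem{Mattila} P. Mattila, \emph{Orthogonal projections, Riesz capacities,
and Minkowski content}, Indiana Univ. Math. J. 39 (1990), 185--198.

\bibitem{NPV} F. Nazarov, Y. Peres, A. Volberg, \emph{The power law for the
Buffon needle probability of the four-corner Cantor set}, Algebra i Analiz 22
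(2010), no. 1, 82--97.

\bibitem{PSch} Y. Peres, W. Schlag, \emph{Two Erd\H{o}s problems on lacunary
sequences: chromatic number and Diophantine approximation}, Bull. London Math.
Soc. 42 (2010), 295--300; arXiv:0706.0223.

\bibitem{PS} Y. Peres, B. Solomyak, \emph{How likely is Buffon's needle to fall
near a planar Cantor set?}, Pacific J. Math. 204 (2002), 473--496.

\end{thebibliography}

\end{document}
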